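\documentclass[11pt]{article}
\usepackage[total={7in,8in}]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\widetilde{\Gamma}}
\newcommand{\n}{\mathfrak{n}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\supp{\operatorname{Supp}}
\title{Local Limit Theorems for Complex Functions on Nilpotent Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Local limit theorems for the convolution powers of complex functions on $\Z^d$ are proved with the Fourier transform. We give a different method, which works on every finitely generated nilpotent group and needs neither positivity, symmetry nor centering. For a finitely supported complex function with a principal part of any order, two conditions on unitary representations are shown to be necessary and sufficient for a local limit theorem in $\ell^1$ with a Schwartz attractor. They also give stability, a uniform local limit theorem and generalized Gaussian bounds. For probability measures the method extends Gnedenko's theorem to nilpotent groups: if a regularly rescaled aperiodic random walk has a non-degenerate limit law, then it satisfies the local limit theorem. In particular, the local limit theorem holds for every aperiodic random walk with a finite second moment, centered or not.
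\end{abstract}

\noindent{\small\bf Keywords:} Convolution Powers, Local Limit Theorems, Nilpotent Groups, Liouville Theorems\\
\noindent{\small\bf Mathematics Subject Classification:} Primary 42A85, 60B15; Secondary 22E25, 35H10

\section{Introduction}

Let $\Gamma$ be a countable group. The convolution of $f,g\in\ell^1(\Gamma)$ is $(f*g)(x)=\sum_yf(xy^{-1})g(y)$, and the convolution powers of $\phi\in\ell^1(\Gamma)$ are $\phi^{(0)}=\delta_e$ and $\phi^{(n)}=\phi^{(n-1)}*\phi$. P. Diaconis and L. Saloff-Coste \cite{DSC} asked how these powers behave when $\phi$ is finitely supported but not positive. E. Randles and Saloff-Coste \cite{RSC17} divided the problem into four parts: the decay of $\|\phi^{(n)}\|_\infty$, local limit theorems, global pointwise bounds, and \textbf{stability}, meaning $\sup_n\|\phi^{(n)}\|_1<\infty$. We address all four on nilpotent groups. We first recall what is known.\\

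\noindent On $\Z$, stability was characterized by V. Thom\'ee \cite{Th} and local limits were determined in \cite{RSC15}. On $\Z^d$, suppose that $|\widehat\phi|<1$ on the torus away from $0$ and that
\[
\log\widehat\phi(\xi)=i\alpha\cdot\xi-P(\xi)+o(\Re P(\xi))
\]
as $\xi\to0$, where the polynomial $P$ is homogeneous for a group of dilations and has positive definite real part. One then says that $0$ is of \textbf{positive homogeneous type}. In this case $\phi$ is stable and
\begin{equation}\label{eq:Zd}
\phi^{(n)}(x)=n^{-\mu}H\big(n^{-E}(x-n\alpha)\big)+o(n^{-\mu})
\end{equation}
uniformly in $x$, where $E$ is a matrix of trace $\mu$ and the attractor $H$ is the heat kernel of $P$ \cite{RSC17}. Randles \cite{R23} extended \eqref{eq:Zd} to certain oscillatory attractors, and P. Alves, Randles and J. Valdovinos \cite{ARV} recently obtained Gaussian error terms of every order. These proofs rest on Fourier inversion. The closest non-commutative work we know concerns continuous time, namely higher-order heat semigroups on nilpotent Lie groups \cite{DERS}.\\

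\noindent For probabilities on $\Z$, the definitive result is Gnedenko's: an aperiodic walk in the domain of attraction of a stable law satisfies the local limit theorem \cite{GK}. On nilpotent groups the known theorems need much more. G. Alexopoulos \cite{Al} treated centered, finitely supported walks, in fact on all groups of polynomial growth. Z.-Q. Chen, T. Kumagai, Saloff-Coste, J. Wang and T. Zheng \cite{CKSWZ} treated a class of symmetric long-range walks. E. Breuillard \cite{Br} and Diaconis and R. Hough \cite{DH} studied the Heisenberg group. Hough \cite{Ho} and T. B\'enard and Breuillard \cite{BB2} treated non-lattice measures with moments of high order on nilpotent Lie groups, the latter allowing a drift.\\

\noindent From now on, $\Gamma$ is an infinite, finitely generated nilpotent group. Its torsion subgroup is finite, and the quotient is a lattice in a simply connected nilpotent Lie group $N$. We identify $N$ with its Lie algebra $\n=\R^d$ by the exponential map, so that $x^k=kx$ and Lebesgue measure is a Haar measure. An element of $\Gamma$ and its image in $N$ are denoted by the same letter. Let $\kappa$ be the covolume of the lattice divided by the order of the torsion subgroup. To handle drift we use the space-time groups
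\[
G=N\times\R\qquad\text{and}\qquad\GG=\Gamma\times\Z,
\]
whose last coordinate is called $t$.

\begin{definition}
A \textbf{scaling} is a sequence of maps $D_n(x,t)=(A_n(x-t\alpha_n),\,t/n)$, with $A_n\in\operatorname{Gl}(\R^d)$ and $\alpha_n\in\R^d$, which has the following properties.
\begin{enumerate}
\item[(S1)] There are $C>0$ and $0<a\le b$ such that $\|D_nD_m^{-1}\|\le C(m/n)^a$ and $\|D_mD_n^{-1}\|\le C(n/m)^b$ for all $m\le n$.
\item[(S2)] The group laws $p\cdot_nq=D_n(D_n^{-1}p\cdot D_n^{-1}q)$ on $\R^{d+1}$ converge pointwise to a limit $p\bullet q$.
\end{enumerate}
We put $J_n=|\det A_n|$, $G_\infty=(\R^{d+1},\bullet)$ and $N_\infty=\{p\in G_\infty:t(p)=0\}$.
\end{definition}

\noindent Condition (S1) is a weak form of regular variation. Condition (S2) is the space-time version of the approximate dilations of \cite{CKSWZ}. It is automatic if $N$ is abelian, or if the $A_n$ are automorphisms and $\alpha_n=0$. The laws $\cdot_n$ are polynomials of bounded degree, so their coefficients converge and $G_\infty$ is a nilpotent Lie group in exponential coordinates.

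The main case is a \textbf{power scaling} $(E,\alpha)$. Here $\alpha_n=\alpha$ and $A_n=n^{-E}$, where $EX_j=w_jX_j$ for a basis $X_1,\dots,X_d$ of $\n$ and positive rational weights $w_j$. Then (S1) holds. Condition (S2) says that $[X_i,X_j]$ involves only basis vectors of weight at least $w_i+w_j$, and $[\alpha,X_j]$ only those of weight at least $1+w_j$. We use coordinates in this basis, put $\mu=\sum_jw_j$, and define $D_r$ for all real $r\ge1$. The maps $\tau_r(y,t)=(r^Ey,rt)$ are automorphisms of $G_\infty$.

\begin{definition}
Let $\phi:\Gamma\to\mathbb{C}$ be finitely supported with $\sum\phi=1$, let $(E,\alpha)$ be a power scaling, and put $m_\beta=\sum_x\phi(x)(x-\alpha)^\beta$ for $\beta\in\mathbb{N}^d$. Suppose that $m_\beta=0$ whenever $0<w\cdot\beta<1$. We then say that $\phi$ has the \textbf{principal part} $\Lambda$, where $\Lambda$ is the left-invariant operator on $G_\infty$ given by
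\[
\Lambda u(p)=\Big(\partial_s+\sum_{w\cdot\beta=1}\frac{m_\beta}{\beta!}\partial_y^\beta\Big)u\big(p\bullet(y,s)\big)\Big|_{(y,s)=0}.
\]
\end{definition}

\noindent For a unitary representation $\pi$ of $\Gamma$, put $\pi(\phi)=\sum_x\phi(x)\pi(x)$. For a unitary representation $\pi$ of $G_\infty$ and a smooth vector $v$, let $\pi(\Lambda)v$ be the value at $0$ of $\Lambda$ applied to $p\mapsto\pi(p)v$. Our two conditions are these.
\begin{enumerate}
\item[(A)] For every non-trivial irreducible unitary representation $\pi$ of $\Gamma$, the spectral radius of $\pi(\phi)$ is less than $1$.
\item[(P)] For every irreducible unitary representation $\pi$ of $G_\infty$ which is non-trivial on $N_\infty$, and every $\lambda\ge0$, the operator $\pi(\Lambda)-\lambda$ is injective on smooth vectors.
\end{enumerate}
On $\Z^d$, (A) says that $|\widehat\phi|<1$ away from $0$. There $\pi(\Lambda)$ is a number $i\omega-P(\xi)$ with $\omega\in\R$ arbitrary, so (P) says that $\Re P$ is positive definite. Thus (A) and (P) extend the notion of positive homogeneous type.

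For $r\ge1$, let $B_r=\{p\in G:|D_rp|\le1\}$, where $|\cdot|$ is the maximum norm. Let $\ell_r(p)$ be the least number of elements of $B_r$ whose product is $p$.

\begin{theorem}\label{thm:complex}
Let $\phi:\Gamma\to\mathbb{C}$ be finitely supported, with principal part $\Lambda$ for a power scaling $(E,\alpha)$. The following are equivalent.
\begin{enumerate}
\item Conditions (A) and (P) hold.
\item There is a Schwartz function $H$ on $\R^d$ such that
$\sum_{x\in\Gamma}\big|\phi^{(n)}(x)-\kappa n^{-\mu}H\big(n^{-E}(x-n\alpha)\big)\big|\to0$.
\end{enumerate}
When they hold, $\phi$ is stable, $\int H=1$, and
\begin{equation}\label{eq:LLT}
\phi^{(n)}(x)=\kappa n^{-\mu}H\big(n^{-E}(x-n\alpha)\big)+o(n^{-\mu})
\end{equation}
uniformly for $x\in\Gamma$. In particular, $n^{\mu}\|\phi^{(n)}\|_\infty\to\kappa\|H\|_\infty>0$. Moreover, there are $C,c>0$ such that
\begin{equation}\label{eq:Gauss}
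|\phi^{(n)}(x)|\le Cn^{-\mu}\exp\big(Cn/r-c\,\ell_r(x,n)\big)
\end{equation}
for all $x\in\Gamma$ and $1\le r\le n$.
\end{theorem}

\noindent Optimizing in $r$ turns \eqref{eq:Gauss} into a generalized Gaussian bound. For instance, let $\alpha=0$, let $m\ge2$ be an integer, and give weight $j/m$ to the $j$th layer of the lower central series. If $|x|_\Gamma$ denotes word length, we obtain
\begin{equation}\label{eq:word}
|\phi^{(n)}(x)|\le Cn^{-\mu}\exp\Big(-c\big(|x|_\Gamma^m/n\big)^{1/(m-1)}\Big).
\end{equation}

\begin{example}\label{ex:Heis}
Let $\Gamma$ be the discrete Heisenberg group with its usual generators $g_1,g_2$. Let $\phi_j$ equal $1/2$ at $e$, $1/3$ at $g_j^{\pm1}$, $-1/12$ at $g_j^{\pm2}$, and $0$ elsewhere; this is a one-dimensional example from \cite{R23}, placed along $g_j$. Theorem \ref{thm:complex} applies to $\phi_1*\phi_2$ with $\mu=1$, and to its translate $\delta_{g_1}*\phi_1*\phi_2$ with $\mu=7/4$. So a translation can change the rate of decay, which cannot happen on $\Z^d$. The details are in Section \ref{sec:ex}.
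\end{example}

\noindent We turn to probabilities, with no restriction on the support. A probability $\phi$ on $\Gamma$ is \textbf{aperiodic} if $|\sum_x\phi(x)\chi(x)|<1$ for every non-trivial unitary character $\chi$. Given a scaling, we call a probability $\nu$ on $\R^d$ \textbf{non-degenerate} if the closed subgroup of $G_\infty$ generated by $\supp(\nu)\times\{1\}$ contains $N_\infty$. By the Steinhaus--Weil theorem, this holds whenever $\supp(\nu)$ has positive Lebesgue measure.

\begin{theorem}\label{thm:prob}
Let $\phi$ be an aperiodic probability on $\Gamma$ and let $S_n$ have law $\phi^{(n)}$. Suppose that, for some scaling, $A_n(S_n-n\alpha_n)$ converges in law to a non-degenerate $\nu$. Then $\nu$ has a continuous density $H$ and
\[
\phi^{(n)}(x)=\kappa J_nH\big(A_n(x-n\alpha_n)\big)+o(J_n)
\]
uniformly for $x\in\Gamma$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\phi$ be an aperiodic probability on $\Gamma$ with $\sum_x|x|_\Gamma^2\phi(x)<\infty$. Let $\alpha\in\n$ represent its mean in $\n/[\n,\n]$, and put
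\[
\n^{(0)}=\n^{(1)}=\n,\qquad\n^{(i+1)}=[\n,\n^{(i)}]+[\alpha,\n^{(i-1)}].
\]
Let $E$ act by $i/2$ on a complement of $\n^{(i+1)}$ in $\n^{(i)}$. Then \eqref{eq:LLT} holds uniformly on $\Gamma$, with $\mu=\frac12\sum_{i\ge1}\dim\n^{(i)}$ and a smooth probability density $H$.
\end{corollary}

\noindent The filtration is that of the central limit theorem in \cite{BB1}. To our knowledge, for general $\Gamma$ the corollary is new both for finitely supported walks with drift and for centered walks having only two moments.\\

\noindent Both theorems come from one H\"older estimate, valid at all scales at once. If it failed, we could magnify at the worst scale and find a non-constant, slowly growing solution of either the discrete equation or its limit. Differences along the center reduce this to a Liouville theorem for bounded solutions. No a priori bound on $\phi^{(n)}$ is needed, and so stability is a conclusion. Proving regularity by compactness goes back to M. Avellaneda and F.-H. Lin \cite{AL} and L. Simon \cite{Si}, and homogenization was brought to these groups in \cite{Al}. The passage from H\"older regularity and a central limit theorem to a local one is also familiar; see \cite{BH,CKSWZ}.

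Section \ref{sec:Liou} contains the Liouville theorems. Section \ref{sec:LLT} proves the H\"older estimate and the uniform local limit theorems. Section \ref{sec:Gauss} proves the Gaussian bounds and completes Theorem \ref{thm:complex}. Examples and open questions follow, and elementary facts about scalings are in the appendix.\\

\noindent\textbf{Notation:} We put $\Phi=\phi\otimes\delta_1$ on $\GG$, so that $\Phi^{(n)}=\phi^{(n)}\otimes\delta_n$, and we identify $\Gamma$ with $\Gamma\times\{0\}$. The size of $p\in G$ is measured by
\[
\rho(p)=\min\{n\ge1:|D_np|\le1\}.
\]
For integers $r_k\to\infty$, functions $v_k$ on subsets of $\GG$ \textbf{converge to $V$ at scale $r_k$} if $v_k(p_k)\to V(p)$ whenever $D_{r_k}p_k\to p$ and $p$ is in the domain of $V$.

\section{Liouville Theorems}\label{sec:Liou}

We need three kinds of harmonic functions. A function on $\{0\le t\le n\}\subseteq\GG$, where $n=\infty$ is allowed, is \textbf{$\Phi$-harmonic} if $u(p)=\sum_q\Phi(q)u(pq)$ for $0\le t(p)<n$. For finite $n$, arbitrary bounded values on the last slice determine such a function, namely
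\begin{equation}\label{eq:solve}
u(p)=\sum_q\Phi^{(n-t(p))}(q)\,u(pq).
\end{equation}
A function on $\{t\ge0\}\subseteq G_\infty$ is \textbf{$\Lambda$-harmonic} if $\Lambda u=0$ on $\{t>0\}$ as a distribution. It is \textbf{$\nu$-harmonic} if $u(p)=\int u(p\bullet(y,1))\,\nu(dy)$ for $t(p)\ge0$. All three equations commute with left translations. We call a function \textbf{flat} if it depends only on $t$. Uniform continuity means that $u(pq)-u(p)\to0$ uniformly in $p$ as $q\to e$.

In either $\GG$ or $G_\infty$, let $Z_j$ be the intersection of $\{t=0\}$ with the $j$th term of the upper central series. These normal subgroups increase from $\{e\}$ to $\{t=0\}$, and
\begin{equation}\label{eq:central}
u(zp)=u(pz)\quad\text{if $z\in Z_j$ and $u$ is $Z_{j-1}$-invariant.}
\end{equation}
In each proof of this section we assume that $u$ is $Z_{j-1}$-invariant and show that it is $Z_j$-invariant; flatness follows by induction. The first lemma is a version of the Choquet--Deny theorem, classical for nilpotent groups \cite{DM,Gu}.

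\begin{lemma}\label{lem:CD}
If $\phi$ is an aperiodic probability, every bounded $\Phi$-harmonic function on $\{t\ge0\}$ is flat. If $\nu$ is non-degenerate, every bounded, uniformly continuous $\nu$-harmonic function is flat.
\end{lemma}
\begin{proof}
Let $S$ be the semigroup generated by $\supp(\Phi)$, respectively by $\supp(\nu)\times\{1\}$. The closure of the group $\langle S\rangle$ contains $\{t=0\}$. For $\nu$ this is the hypothesis. For $\phi$ it follows from aperiodicity, because a proper subgroup of $\GG$ lies in the kernel of a non-trivial character.

Any $s_1,s_2\in S$ satisfy $Ss_1\cap Ss_2\ne\emptyset$; otherwise they would generate a free semigroup, contradicting polynomial growth. Hence $\langle S\rangle=S^{-1}S$, and for any finitely many $g_i\in\langle S\rangle$ there is $s\in S$ with all $sg_i\in S$.

We may take $u$ real. Fix $z\in Z_j$ and put $h(p)=u(pz)-u(p)$, which is harmonic by \eqref{eq:central}. Choose $p_k$ with $h(p_k)\to c:=\sup h$. Along a subsequence, $u(p_k\,\cdot)$ converges locally uniformly on $\{t\ge0\}$ to some $u'$. The function $h'(p)=u'(pz)-u'(p)$ is harmonic, uniformly continuous and at most $c$, and $h'(e)=c$. Therefore $h'=c$ on $S$.

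Fix $l\ge1$ and $\epsilon>0$. Approximate $e,z,\dots,z^{l-1}$ by elements $g_i\in\langle S\rangle$ and choose $s$ as above. If the approximation is close enough, uniform continuity gives $h'(sz^i)\ge c-\epsilon$ for $0\le i<l$. Summing, $l(c-\epsilon)\le2\|u\|_\infty$. Thus $c\le0$. The same argument for $-u$ gives $h=0$.
\end{proof}

\noindent For complex $\phi$ we use A. Hulanicki's theorem \cite{Hu} that the $\ell^1$ algebra of a discrete nilpotent group is symmetric. It implies that the spectrum of $f$ in that algebra equals its spectrum in the group $C^*$-algebra, which is the union of the spectra of $\pi(f)$ over all irreducible unitary $\pi$.

\begin{lemma}\label{lem:A}
If (A) holds, every bounded $\Phi$-harmonic function on $\{t\ge0\}$ is flat.
\end{lemma}
\begin{proof}
Pass to $\Gamma/Z_{j-1}$, where (A) persists and any given $z\in Z_j$ is central. For a smooth $2\pi$-periodic function $F(\xi)=\sum_lc_le^{il\xi}$, put $k_F=\sum_lc_l\delta_{z^l}$. Suppose that $F$ vanishes near $0$. Choose a smooth periodic $F_1$ with $0\le F_1\le1$, $F_1(0)=0$ and $F_1F=F$.

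For irreducible $\pi$, Schur's lemma gives $\pi(z)=e^{i\xi}$, so $\pi(k_{F_1}*\phi)=F_1(\xi)\pi(\phi)$. This is zero for trivial $\pi$ and has spectral radius less than $1$ otherwise. By Hulanicki's theorem, the $\ell^1$ spectrum of $k_{F_1}*\phi$ is a compact subset of the open unit disc. Hence
\[
\|k_F*\phi^{(m)}\|_1=\|k_F*(k_{F_1}*\phi)^{(m)}\|_1\longrightarrow0.
\]
Since $\sum_lc_lu(xz^l,n)=\sum_y(k_F*\phi^{(m)})(y)\,u(xy,n+m)$ for every $m$, the left side vanishes. So the Fourier transform of the bounded sequence $l\mapsto u(xz^l,n)$ is supported at $0$, and the sequence is constant.
\end{proof}

\noindent For the limit equation we use the theorem of B. Helffer and J. Nourrigat \cite{HN}: a homogeneous left-invariant differential operator on a graded nilpotent Lie group is hypoelliptic if it is injective on the smooth vectors of every non-trivial irreducible unitary representation. The extra variable in the next proof is a device of S. Agmon \cite{Ag}.

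\begin{lemma}\label{lem:P}
If (P) holds, then $\Lambda$ is hypoelliptic and every bounded $\Lambda$-harmonic function is constant on $\{t>0\}$, up to a null set.
\end{lemma}
\begin{proof}
Consider $\Lambda+\partial_s^2$ on $G_\infty\times\R$, giving $s$ the weight $1/2$. In the representation $\pi\otimes e^{i\sigma s}$ it acts as $\pi(\Lambda)-\sigma^2$. This is injective by (P) if $\pi$ is non-trivial on $N_\infty$. Otherwise $\pi=e^{i\omega t}$ and it equals $i\omega-\sigma^2$, which vanishes only in the trivial representation. So $\Lambda+\partial_s^2$ is hypoelliptic, and hence so is $\Lambda$.

By the closed graph theorem, the derivatives of a solution at the center of a box are bounded by a constant times its supremum on the box. By translation and dilation, a solution of $\Lambda f=0$ satisfies
\begin{equation}\label{eq:interior}
|X_if(p)|\le CR^{-w_i}\sup_{|q|<1}|f(p\bullet\tau_Rq)|,
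\end{equation}
where $X_i$ acts as a left-invariant field on $G_\infty$. The same estimates for $\Lambda+\partial_s^2$ show that its bounded solutions on the whole group are constant. Now $\Lambda(e^{\lambda t}f)=e^{\lambda t}(\Lambda+\lambda)f$. Considering $e^{\lambda t+i\sqrt\lambda s}f$, we obtain:
\begin{equation}\label{eq:entire}
\text{if $\Lambda f=0$ on $G_\infty$ and $e^{\lambda t}f$ is bounded for some $\lambda>0$, then $f=0$.}
\end{equation}

Suppose that $u$ is not $Z_j$-invariant. Then $s\mapsto u((sZ)\bullet p)$ is non-constant for some $Z\in Z_j$ and some $p$. So there is a Schwartz function $k$ with $\widehat k\in C_c^\infty(\R\setminus\{0\})$ for which
\[
f(p)=\int_\R u((sZ)\bullet p)\,k(s)\,ds
\]
is a non-zero bounded solution on $\{t>0\}$. Along each line $s\mapsto(sZ)\bullet p$, the function $f$ is the convolution of its derivative with a fixed integrable function. By \eqref{eq:central} that derivative is the left-invariant derivative $Zf$. Thus \eqref{eq:interior} gives, for a large $R$ and all $T>0$,
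\[
\sup_{t\ge T+R}|f|\le\tfrac12\sup_{t\ge T}|f|.
\]
Consequently $\lambda_*=\sup\{\lambda:e^{\lambda t}f\text{ is bounded on }\{t>0\}\}$ lies in $(0,\infty]$.

Suppose that $\lambda_*=\infty$. For large $\lambda$, choose $p_\lambda$ at which $e^{\lambda t}|f|$ is at least half its supremum. As $f$ is bounded and non-zero, $\lambda t(p_\lambda)\to\infty$. The solutions $q\mapsto f(p_\lambda\bullet\tau_{1/\lambda}q)/f(p_\lambda)$ are defined for $t(q)>-\lambda t(p_\lambda)$, equal $1$ at $0$, and are bounded by $2e^{-t(q)}$. By the interior estimates a subsequence converges locally uniformly, and its limit contradicts \eqref{eq:entire}.

Suppose that $\lambda_*<\infty$. Put $g=e^{\lambda_*t}|f|$ and fix $\epsilon>0$. There are points $p'$ with $T=t(p')$ arbitrarily large and $g(p')\ge e^{-\epsilon T/2}$. The function $ge^{-\epsilon|t-T|}$ is bounded; choose $p_\epsilon$ at which it is at least half its supremum. On $\{t\le1/\epsilon\}$ this function is at most $C_\epsilon e^{-\epsilon T}$, so $t(p_\epsilon)>1/\epsilon$ if $T$ is large. The solutions $q\mapsto f(p_\epsilon\bullet q)/f(p_\epsilon)$ equal $1$ at $0$ and are bounded by $2e^{-\lambda_*t(q)+\epsilon|t(q)|}$ for $t(q)>-1/\epsilon$. Letting $\epsilon\to0$ again contradicts \eqref{eq:entire}.

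Thus $u$ is flat, and the equation reduces to $\partial_tu=0$.
\end{proof}

\noindent In all of these cases, boundedness can be relaxed to slow growth.

\begin{lemma}\label{lem:growth}
Let $u$ be harmonic on $\{t\ge0\}$ in one of the three senses, and assume the corresponding hypothesis on $\phi$, $\nu$ or $\Lambda$ from Lemmas \ref{lem:CD}--\ref{lem:P}. Suppose that $|u(pq)-u(p)|\le\sigma(q)<\infty$ whenever both values are defined, where $\sigma(z^l)=o(l)$ for every $z$. On $G_\infty$, suppose also that $\sigma(q)\to0$ as $q\to0$. Then $u$ is flat.
\end{lemma}
\begin{proof}
For $z\in Z_j$, the function $h(p)=u(zp)-u(p)$ is harmonic and uniformly continuous. By \eqref{eq:central} it is bounded by $\sigma(z)$, so it is flat. Hence $l\,h(p)=u(z^lp)-u(p)=u(pz^l)-u(p)=o(l)$, and $h=0$.
\end{proof}

\section{Local Limit Theorems}\label{sec:LLT}

Throughout this section we are in one of two cases. In the \textbf{complex case}, $\phi$ is as in Theorem \ref{thm:complex} and satisfies (A) and (P). In the \textbf{probabilistic case}, the hypotheses of Theorem \ref{thm:prob} hold. We fix $\theta=\min\{a,1\}/2$. Each case needs one lemma in order to pass to the limit in the discrete equation.

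\begin{lemma}\label{lem:Taylor}
Let $\phi$ have principal part $\Lambda$ and let $\psi\in C_c^\infty(G_\infty)$. As $r\to\infty$, the functions
\[
\psi_r^\pm(p)=r\Big(\sum_q\Phi(q)\,\psi\big(p\cdot_r(\pm D_rq)\big)-\psi(p)\Big)
\]
have uniformly bounded supports and converge uniformly: $\psi_r^+\to\Lambda\psi$ and $\psi_r^-\to\Lambda^\top\psi$, where $\Lambda^\top$ is the formal transpose.
\end{lemma}
\begin{proof}
For $q=(x,1)$ we have $D_rq=(r^{-E}(x-\alpha),1/r)$. Expand $(y,s)\mapsto\psi(p\cdot_r\pm(y,s))$ at $0$ to an order so high that the remainder contributes $o(1/r)$. This is uniform in $p$, because the coefficients of $\cdot_r$ converge. A monomial of weight $w'$ contributes $r^{-w'}$ times a moment of $\Phi$. The moments with $0<w'<1$ vanish, and those with $w'=1$ give the stated limits.
\end{proof}

\noindent For $u$ on $\GG$, a change of variables gives
\begin{equation}\label{eq:parts}
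\sum_p\psi(D_rp)\Big(\sum_q\Phi(q)u(pq)-u(p)\Big)=\frac1r\sum_pu(p)\,\psi_r^-(D_rp).
\end{equation}
By Lemma \ref{lem:app}(3), a continuous limit at scale $r_k$ of $\Phi$-harmonic functions therefore solves $\Lambda V=0$ in the interior of its domain.

\begin{lemma}\label{lem:tail}
In the probabilistic case, $\Phi^{(m)}\{\rho>\lambda m\}\le C/\lambda$ for all $m\ge1$ and $\lambda>0$.
\end{lemma}
\begin{proof}
Let $W_n$ be the random walk on $\GG$ with step law $\Phi$. The laws of $D_nW_n$ are tight, so by Lemma \ref{lem:app}(1) there is $K\ge1$ with $\mathbb{P}(\rho(W_n)>Kn)\le1/4$ for all $n\ge1$. Let $C_1$ be as in Lemma \ref{lem:app}(2). If $\rho(W_j)>C_1Kn$ and $\rho(W_j^{-1}W_n)\le Kn$, then $\rho(W_n)>Kn$. Stopping at the first $j$ with $\rho(W_j)>C_1Kn$, as in Ottaviani's inequality, we get
\[
\mathbb{P}\Big(\max_{j\le n}\rho(W_j)>C_1Kn\Big)\le\frac{1/4}{3/4}=\frac13.
\]
Take $n=km$. With probability at least $2/3$, the $k$ independent increments $W_{(i-1)m}^{-1}W_{im}$ all satisfy $\rho\le C_1^2Kkm$. Hence $\Phi^{(m)}\{\rho>C_1^2Kkm\}\le1/k$.
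\end{proof}

\noindent We come to the central estimate.

\begin{proposition}\label{prop:Holder}
In both cases there is $C$ such that, for every $n$ and every bounded $\Phi$-harmonic function $u$ on $\{0\le t\le n\}$,
\[
[u]:=\sup_{t(p)\le t(q)}\Big(\frac{n-t(p)}{\rho(p^{-1}q)}\Big)^\theta|u(p)-u(q)|\le C\|u\|_\infty.
\]
Here $\|u\|_\infty$ is the supremum over the whole slab.
\end{proposition}
\begin{proof}
Note that $[u]$ is finite, since $\rho\ge1$. Suppose that $\|u_k\|_\infty\le1$ and $[u_k]\to\infty$. Choose a pair of points realizing at least half of $[u_k]$. Translate on the left so that the pair is $(e,q_k)$, discard negative times, and call the new final time $n_k$. With $r_k=\rho(q_k)$ we have $(n_k/r_k)^\theta\ge[u_k]/4\to\infty$. Constants are harmonic, and hence so is
\[
v_k=\frac{u_k-u_k(e)}{u_k(q_k)-u_k(e)}.
\]
It satisfies $v_k(e)=0$, $v_k(q_k)=1$ and
\begin{equation}\label{eq:vk}
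|v_k(p)-v_k(q)|\le4\big(\rho(p^{-1}q)/r_k\big)^\theta\qquad\text{if }\min\{t(p),t(q)\}\le n_k/2.
\end{equation}
In particular $|v_k|\le4(\rho/r_k)^\theta$ on the whole slab. We pass to subsequences freely.

\emph{Suppose that $r_k$ is bounded.} We may assume that $q_k$ is constant and that $v_k\to v$ pointwise on $\{t\ge0\}$. We have $\sum|\Phi|\rho^\theta<\infty$, by finite support or by Lemma \ref{lem:tail}. So $v$ is $\Phi$-harmonic by dominated convergence. Also $|v(pq)-v(p)|\le4\rho(q)^\theta$, and $\rho(z^l)^\theta=O(l^{\theta/a})=o(l)$ by Lemma \ref{lem:app}(1). By Lemma \ref{lem:growth}, $v$ is flat. A flat $\Phi$-harmonic function is constant, whereas $v$ takes the values $0$ and $1$.

\emph{Suppose that $r_k\to\infty$.} By \eqref{eq:vk} and Lemma \ref{lem:app}(4), we may assume that $v_k$ converges at scale $r_k$ to a function $V$ on $\{t\ge0\}\subseteq G_\infty$. We may also assume that $D_{r_k}q_k\to q_*$. Then $V(0)=0$, $V(q_*)=1$ and, by Lemma \ref{lem:app}(1),
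\[
|V(p\bullet q)-V(p)|\le C\max\{|q|^{\theta/a},|q|^{\theta/b}\}.
\]
In the complex case, $V$ is $\Lambda$-harmonic by \eqref{eq:parts}. By Lemma \ref{lem:growth} it is flat, hence constant, a contradiction.

In the probabilistic case, use the identity
\begin{equation}\label{eq:mean}
v_k(p)=\sum_q\Phi^{(m)}(q)\,v_k(pq),\qquad 0\le m\le r_k,
\end{equation}
which is valid for large $k$ if $D_{r_k}p$ stays bounded. Here $|v_k(pq)|\le C(1+\rho(q)/r_k)^\theta$. By Lemma \ref{lem:tail} and $\theta<1$, the terms with $\rho(q)>Rr_k$ contribute $o(1)$ as $R\to\infty$, uniformly in $k$ and $m$. Taking $m=r_k$ and using convergence in law, we find that $V$ is $\nu$-harmonic. By Lemma \ref{lem:growth} it is flat, so $V=1$ on the slice through $q_*$. Now take $p=e$ and $m=t(q_k)\le r_k$ in \eqref{eq:mean}. The left side is $0$ and the right side tends to $1$, a contradiction.
\end{proof}

\noindent The next lemma is immediate from the hypotheses in the probabilistic case. In the complex case it is where stability is proved.

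\begin{lemma}\label{lem:stable}
In both cases:
\begin{enumerate}
\item $\sup_n\|\phi^{(n)}\|_1<\infty$;
\item $\sup_n\sum_{|D_np|>R}|\Phi^{(n)}(p)|\to0$ as $R\to\infty$;
\item $\sum_x\phi^{(n)}(x)\,g(A_n(x-n\alpha_n))$ converges for every $g\in C_c(\R^d)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the complex case. Let $n_k\to\infty$ and let $u_k$ be uniformly bounded $\Phi$-harmonic functions on $\{0\le t\le n_k\}$. Suppose that their values on the last slice converge at scale $n_k$ to $g\in C_c(\R^d)$. We claim that $u_k(e)$ converges to a number which depends only on $g$, and which is $0$ if $g=0$.

By Proposition \ref{prop:Holder}, every subsequence has a further subsequence converging at scale $n_k$ to a bounded continuous function $U$ on $\{0\le t<1\}$. Extend $u_k$ and $U$ by zero to later times. For $\psi$ supported in $\{t>0\}$, the left side of \eqref{eq:parts} with $r=n_k$ is $-\sum_{t(p)=n_k}u_k(p)\psi(D_{n_k}p)$. Multiplying by $\kappa J_{n_k}$ and passing to the limit gives
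\[
\int U\,\Lambda^\top\psi=-\int_{\R^d}g(y)\psi(y,1)\,dy.
\]
So the difference of two limits with the same $g$ is bounded and $\Lambda$-harmonic, and it vanishes for $t>1$. By Lemma \ref{lem:P} it vanishes on $\{0<t<1\}$, and by continuity at $0$. If $g=0$, this applies to $U$ itself. The claim follows.

If (1) fails, choose $n_k$ such that $M_k=\|\phi^{(n_k)}\|_1=\max_{m\le n_k}\|\phi^{(m)}\|_1\to\infty$. Use \eqref{eq:solve} with final values $M_k^{-1}\,\overline{\operatorname{sgn}\Phi^{(n_k)}}$. Then $\|u_k\|_\infty\le1$, $g=0$ and $u_k(e)=1$, contradicting the claim.

By (1), bounded final values now give uniformly bounded solutions. If (2) fails, there are $R_k\to\infty$ and $n_k$ for which the sums stay bounded below, and $n_k\to\infty$ by finite support. Take final values $\overline{\operatorname{sgn}\Phi^{(n_k)}(p)}$ where $|D_{n_k}p|>R_k$, and $0$ elsewhere. Again $g=0$, a contradiction. For (3), apply the claim to the final values $g(A_n(x-n\alpha))$.
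\end{proof}

\begin{theorem}\label{thm:main}
In both cases there is a continuous integrable function $H$ on $\R^d$, with $\int H=1$, such that
\[
\phi^{(n)}(x)=\kappa J_nH\big(A_n(x-n\alpha_n)\big)+o(J_n)
\]
uniformly for $x\in\Gamma$.
\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:Holder} to \eqref{eq:solve}, with $p=e$, $q=y\in\Gamma$ and arbitrary final values of modulus at most $1$. By Lemma \ref{lem:stable}(1) and duality,
\begin{equation}\label{eq:l1}
\|\delta_y*\phi^{(n)}-\phi^{(n)}\|_1\le C(\rho(y)/n)^\theta.
\end{equation}
We first deduce a sup-norm bound. Fix $0<\epsilon<1/2$ and let $n\ge1/\epsilon$. Let $\sigma$ be the uniform probability on $\{y\in\Gamma:\rho(y)\le\epsilon n\}$. By Lemma \ref{lem:app}(3) and (S1), $\|\sigma\|_\infty\le C_\epsilon J_n$. With $n_1=\lceil n/2\rceil$ and $n_2=\lfloor n/2\rfloor$, write
\[
\phi^{(n)}=\sigma*\phi^{(n)}+\big(\phi^{(n_1)}-\sigma*\phi^{(n_1)}\big)*\phi^{(n_2)}.
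\]
By (S1), $J_{n_2}\le CJ_n$. Thus \eqref{eq:l1} shows that $s_n=\|\phi^{(n)}\|_\infty/J_n$ satisfies $s_n\le C_\epsilon+C\epsilon^\theta s_{n_2}$, with $C$ independent of $\epsilon$. Choosing $C\epsilon^\theta\le1/2$, we see by induction that $s_n$ is bounded.

Put $f_n=\phi^{(n)}/(\kappa J_n)$, viewed as a function on the slice $t=n$. Convolving \eqref{eq:l1} at time $n_1$ with $\phi^{(n_2)}$ gives
\begin{equation}\label{eq:linf}
|f_n|\le C,\qquad|f_n(yx)-f_n(x)|\le C(\rho(y)/n)^\theta.
\end{equation}
By Lemma \ref{lem:app}(4), every subsequence has a further subsequence converging at scale $n$ to a continuous function $H$. Lemmas \ref{lem:stable}(3) and \ref{lem:app}(3) determine $\int gH$ for all $g\in C_c(\R^d)$, so the whole sequence converges. By Lemma \ref{lem:stable}(1) and (2), $H$ is integrable with $\int H=1$. This proves the theorem uniformly on sets where $D_n(x,n)$ is bounded.

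Finally, suppose that $|f_{n_k}(x_k)|\ge\eta>0$, where $n_k\to\infty$ and $|D_{n_k}(x_k,n_k)|\to\infty$. By \eqref{eq:linf} there is $\epsilon>0$ such that $|f_{n_k}(yx_k)|\ge\eta/2$ whenever $\rho(y)\le\epsilon n_k$. There are at least $c_\epsilon/J_{n_k}$ such $y$. By Lemma \ref{lem:app}(1) and (2), $|D_{n_k}(yx_k,n_k)|\to\infty$ uniformly in these $y$. This contradicts Lemma \ref{lem:stable}(2). So $f_n$ is small wherever $n$ and $|D_n(x,n)|$ are large. It follows that $H$ vanishes at infinity and that the convergence is uniform on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prob}]
Apply Theorem \ref{thm:main}. By Lemma \ref{lem:app}(3), $\int gH=\int g\,d\nu$ for $g\in C_c(\R^d)$, so $H$ is the density of $\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use the following results of B\'enard and Breuillard \cite{BB1}. The filtration satisfies $[\n^{(i)},\n^{(j)}]\subseteq\n^{(i+j)}$. If the step law has a finite second moment and non-singular covariance in $\n/[\n,\n]$, then $Y_n=n^{-E}\big(S_n\cdot(-n\alpha)\big)$ converges in law to a measure with a smooth density.

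Since also $[\alpha,\n^{(i)}]\subseteq\n^{(i+2)}$, the pair $(E,\alpha)$ is a power scaling. The covariance is non-singular, for otherwise some non-trivial character would be constant on $\supp(\phi)$. Now $D_n(S_n,n)=(Y_n,0)\cdot_n(0,1)$. By (S2), $n^{-E}(S_n-n\alpha)$ therefore converges in law to a measure with a smooth density, and Theorem \ref{thm:prob} applies.
\end{proof}

\section{Gaussian-type Estimates}\label{sec:Gauss}

For finitely supported $\phi$, the tightness in Lemma \ref{lem:stable} improves by iteration to exponential decay.

\begin{proposition}\label{prop:Gauss}
In the complex case \eqref{eq:Gauss} holds. For the weights described before \eqref{eq:word}, so does \eqref{eq:word}.
\end{proposition}
\begin{proof}
By (S2) there is an integer $L\ge2$ with $B_rB_r\subseteq B_{Lr}$ for all $r\ge1$. Hence $\ell_{Lr}\le\ell_r/2+1$. Put $C_0=\sup_{n\ge0}\|\phi^{(n)}\|_1\ge1$ and $K=3C_0$. By Lemma \ref{lem:stable}(2), choose $R\ge1$ so that $|\Phi^{(n)}|$ has mass at most $K^{-L}$ outside $B_{Rn}$ for all $n\ge1$. Since $p=(p/k)^k$, there is $R'\ge1$ with $\ell_r\le R'$ on $B_{Rr}$ for every $r$. Choose $\epsilon>0$ such that $e^{\epsilon R'}\le3/2$ and $\sum|\Phi|e^{\epsilon\ell_1}\le K$. We claim that, for $r=1,L,L^2,\dots$,
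\begin{equation}\label{eq:weight}
\sum|\Phi^{(n)}|e^{\epsilon\ell_r}\le K\qquad(0\le n\le r).
\end{equation}
This holds for $r=1$. Assume it for $r$, and let $n\le Lr$. As $\ell_r$ is subadditive, $\sum|\Phi^{(n)}|e^{\epsilon\ell_r}\le K^L$. Split the next sum at $B_{RLr}$ and apply the Cauchy--Schwarz inequality to the outer part:
\[
\sum|\Phi^{(n)}|e^{\epsilon\ell_{Lr}}\le\tfrac32C_0+e^{\epsilon}(K^{-L})^{1/2}(K^L)^{1/2}\le K.
\]
This proves \eqref{eq:weight}.

For real $1\le r\le n$, compare $r$ with the largest power of $L$ not exceeding it. Subadditivity then gives $\sum|\Phi^{(m)}|e^{\epsilon\ell_r}\le e^{Cn/r}$ for all $m\le n$. Write $\Phi^{(n)}=\Phi^{(n_1)}*\Phi^{(n_2)}$ as before. In any factorization of $(x,n)$ into two factors, one factor has $\ell_r\ge\ell_r(x,n)/2$. Use the weighted bound on that factor and the sup-norm bound \eqref{eq:linf} on the other. This gives \eqref{eq:Gauss} with $c=\epsilon/2$.

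For the weights $j/m$, the projection of $B_r$ to $N$ has diameter $O(r^{1/m})$ in a left-invariant Riemannian metric \cite{Gu}. Hence $\ell_r(x,n)\ge c|x|_\Gamma r^{-1/m}$. Let $M$ be a large constant. If $|x|_\Gamma\le Mn^{1/m}$, then \eqref{eq:word} follows from the sup-norm bound. If $|x|_\Gamma>Mn$, then $\phi^{(n)}(x)=0$. Otherwise take $r=(Mn/|x|_\Gamma)^{m/(m-1)}$ in \eqref{eq:Gauss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Given $H$, put $K(y,t)=t^{-\mu}H(t^{-E}y)$ for $t>0$. We shall use that Riemann sums of a rapidly decreasing function have uniformly small tails. Indeed, by Lemma \ref{lem:app}(2) and (3), the slice $t=n$ has $O((Rn)^\mu)$ points in $B_{Rn}$.

$(1)\Rightarrow(2)$. Stability, \eqref{eq:LLT} and \eqref{eq:Gauss} have been proved. Since $B_n^{2^j}\subseteq B_{L^jn}$, we have $\ell_n(p)\ge c|D_np|^c$ for some $c>0$. Thus \eqref{eq:Gauss} with $r=n$ shows that $H$ decreases faster than every power. Together with \eqref{eq:LLT} and Lemma \ref{lem:stable}(2), this gives convergence in $\ell^1$.

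The function $p\mapsto\Phi^{(-t(p))}(p^{-1})$ solves the discrete equation for $t(p)<0$. By \eqref{eq:LLT} and \eqref{eq:parts}, $\Lambda$ therefore annihilates $p\mapsto K(-p)$ on $\{t<0\}$. By Lemma \ref{lem:P} and the interior estimates, this function is smooth and its left-invariant derivatives decrease rapidly on the slice $t=-1$. Coordinate derivatives are combinations of these with polynomial coefficients. So $H$ is a Schwartz function.

$(2)\Rightarrow(1)$. For $z\in\Gamma$ we have $D_nz\to0$, so (2) implies $\|\delta_z*\phi^{(n)}-\phi^{(n)}\|_1\to0$. Let $\pi$ be a non-trivial irreducible unitary representation of $\Gamma$. In the first $Z_j$ on which $\pi$ is non-trivial, choose $z\notin\ker\pi$. By Schur's lemma, $\pi(z)$ is a scalar different from $1$. Hence $\|\pi(\phi)^n\|\to0$, which gives (A).

Next, (2) implies $\int H=1$. For $\psi\in C_c^\infty(\{t>0\})$, the sum $\sum_{n\ge0}\sum_p\Phi^{(n)}(p)\psi_r^+(D_rp)$ telescopes to zero. By (2) and Lemma \ref{lem:Taylor},
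\begin{equation}\label{eq:weak}
\int K\,\Lambda\psi=0.
\end{equation}
Suppose that $\pi(\Lambda)v=\lambda v$, where $\pi$ is an irreducible unitary representation of $G_\infty$, $v$ is a smooth unit vector and $\lambda\ge0$. Put $u(p)=e^{-\lambda t(p)}\langle\pi(p)v,v\rangle$. Then $\Lambda u=0$. On $\{t\ge0\}$ we have $|u|\le1$, and the derivatives of $u$ grow at most polynomially. By the decay of $K$, \eqref{eq:weak} extends to $\psi(q)=\chi(t(q))u(z\bullet q)$ for $z\in N_\infty$ and $\chi\in C_c^\infty(0,\infty)$. Here $\Lambda\psi(q)=\chi'(t(q))u(z\bullet q)$, so
\[
\int_{t(q)=s}K(q)\,u(z\bullet q)\,dq
\]
is independent of $s>0$. Letting $s\to0$ shows that it equals $u(z)$. Changing variables and dilating, we get
\[
|u(z)-u(0)|\le\int_{t(q)=1}\big|K\big((-\tau_{1/s}z)\bullet q\big)-K(q)\big|\,dq,
\]
which tends to $0$ as $s\to\infty$. Thus $\pi(z)v=v$ for all $z\in N_\infty$. Since $N_\infty$ is normal and $\pi$ is irreducible, $\pi$ is trivial on $N_\infty$. This proves (P).
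\end{proof}

\section{Examples}\label{sec:ex}

Our first example shows that Theorem \ref{thm:complex} applies on every $\Gamma$, with arbitrary even orders and with drift.

\begin{example}[Products of one-dimensional schemes]
Let $g_1,\dots,g_k$ generate $\Gamma$ and let $g_0\in\Gamma$. For $1\le j\le k$, let $c_j:\Z\to\mathbb{C}$ be finitely supported, with $|\widehat{c_j}|<1$ away from $2\pi\Z$ and
\[
\widehat{c_j}(\xi)=1-\gamma_j\xi^{m_j}+O(\xi^{m_j+1}),\qquad m_j\text{ even},\quad\Re\gamma_j>0.
\]
Put $\phi_j=\sum_lc_j(l)\delta_{g_j^l}$ and $\phi=\delta_{g_0}*\phi_1*\cdots*\phi_k$.

In the Lie algebra of $G$, give $Y_0=(g_0,1)$ weight $1$ and $Y_j=(g_j,0)$ weight $1/m_j$. Let $\mathfrak{g}_s$ be the span of those $Y_j$, and those iterated brackets of them, whose total weight is at least $s$. Choose a basis of $\n$ adapted to the spaces $\mathfrak{g}_s\cap\n$, and let $w_i$ be the largest $s$ with $X_i\in\mathfrak{g}_s$. With $\alpha=g_0$, this is a power scaling. The Lie algebra of $G_\infty$ is the associated graded algebra, which is generated by the classes $\overline Y_j$ in the assigned weights. Expanding each factor of $\Phi$ as in Lemma \ref{lem:Taylor} shows that $\phi$ has the principal part
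\[
\Lambda=\overline Y_0-\sum_{j=1}^k\gamma_j\,(i\overline Y_j)^{m_j}.
\]
If $\pi(\Lambda)v=\lambda v$ with $v\ne0$ and $\lambda\ge0$, then the real part of the inner product with $v$ gives
\[
\lambda\|v\|^2+\sum_{j=1}^k\Re\gamma_j\,\|\pi(\overline Y_j)^{m_j/2}v\|^2=0.
\]
So $\lambda=0$ and $\pi(\overline Y_j)v=0$ for $j\ge1$, and then also $\pi(\overline Y_0)v=0$. Hence $v$ is invariant, which proves (P).

For (A), note that each $\pi(\phi_j)$ is a contraction. Suppose that $\|\pi(\phi)v_l\|\to1$ for unit vectors $v_l$. The spectral theorem for $\pi(g_k)$ gives $\pi(g_k)v_l-v_l\to0$ and $\pi(\phi_k)v_l-v_l\to0$. Repeating this with $g_{k-1},\dots,g_1$, we find that $\pi(z)v_l-v_l\to0$ for all $z\in\Gamma$. For non-trivial irreducible $\pi$ this is impossible, because some $\pi(z)$ is a scalar different from $1$.

In Example \ref{ex:Heis}, $m_1=m_2=4$. The center has weight $1/2$ if $g_0=e$. If $g_0=g_1$, it is spanned by $[Y_0,Y_2]$ and has weight $5/4$. This gives $\mu=1$ and $\mu=7/4$.
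\end{example}

\begin{example}[An obstruction which characters do not detect]
On the Heisenberg group, let $z=[g_1,g_2]$ and, for real $\gamma$, put
\[
\phi=\tfrac12\delta_e+\tfrac18\big(\delta_{g_1}+\delta_{g_1^{-1}}+\delta_{g_2}+\delta_{g_2^{-1}}\big)+\tfrac{i\gamma}2\big(\delta_z-\delta_{z^{-1}}\big).
\]
Its projection to $\Z^2$ is the lazy simple random walk for every $\gamma$. With $\alpha=0$ and weights $1/2,1/2,1$, we have $\Lambda=\partial_t+(X_1^2+X_2^2)/8+i\gamma X_3$. In a Schr\"odinger representation with $\pi(X_3)=ih$ and $\pi(\partial_t)=i\omega$, the eigenvalues of $\pi(\Lambda)$ are $i\omega-(2l+1)|h|/8-\gamma h$ for $l\ge0$. So (P) holds exactly when $|\gamma|<1/8$. For $|\gamma|\ge1/8$, statement (2) of Theorem \ref{thm:complex} fails.
\end{example}

\section{Discussion and Future Directions}

Theorem \ref{thm:complex} is the non-commutative counterpart of the theory at a single point of positive homogeneous type. We have not treated several such points, or the oscillatory attractors of \cite{R23}. The scaling is also part of our data. It would be interesting to know whether a stable, finitely supported $\phi$ on a nilpotent group, with $\sum\phi=1$ and satisfying (A), always has a principal part satisfying (P). On $\Z$ this is Thom\'ee's theorem.

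Because our proofs use compactness, they give no rate for the error in \eqref{eq:LLT}, in contrast with \cite{Al,ARV}. We have not considered finite extensions of nilpotent groups, where the principal part should involve correctors. Finally, discreteness enters at the bounded scales in Proposition \ref{prop:Holder}. A substitute for that step might reduce the moment assumptions in the non-lattice theorem of \cite{BB2}.

\appendix
\section{Appendix}

\begin{lemma}\label{lem:app}
Every scaling has the following properties.
\begin{enumerate}
\item For all $p\in G$ and $n\ge1$,
\[
|D_np|\le C\max\Big\{\Big(\frac{\rho(p)}n\Big)^a,\Big(\frac{\rho(p)}n\Big)^b\Big\},\qquad\rho(p)\le1+Cn\max\big\{|D_np|^{1/a},|D_np|^{1/b}\big\}.
\]
\item There is $C_1\ge1$ with $\rho(pq)\le C_1\max\{\rho(p),\rho(q)\}$. Also $\rho(p^{-1})=\rho(p)$.
\item If $g\in C_c(G_\infty)$, $r\to\infty$ and $m/r\to s\in\R$, then
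\[
\kappa J_r\sum_{x\in\Gamma}g(D_r(x,m))\to\int g(y,s)\,dy,\qquad\frac{\kappa J_r}r\sum_{p\in\GG}g(D_rp)\to\int g.
\]
The number of $y\in\Gamma$ with $\rho(y)\le n$ lies between $c/J_n$ and $C/J_n$.
\item Let $r_k\to\infty$, and let $v_k$ be defined on slabs or slices of $\GG$. Suppose that, on each set $\{|D_{r_k}p|\le R\}$, the $v_k$ are uniformly bounded and satisfy $|v_k(p)-v_k(q)|\le C_R(\rho(p^{-1}q)/r_k)^\theta$ for large $k$. Then a subsequence converges at scale $r_k$ to a continuous function. The same holds with $qp^{-1}$ in place of $p^{-1}q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By (S1), $D_n\to0$, so $\rho$ is finite. For the first inequality, apply (S1) to $D_nD_{\rho(p)}^{-1}$. For the second, let $\lambda=C|D_np|>0$, with $C$ from (S1). Then $|D_mp|\le1$ for $m=\lceil n\lambda^{1/a}\rceil$ if $\lambda\ge1$, and for $m=\lceil n\lambda^{1/b}\rceil$ if $\lambda<1$.

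(2) With $n=\max\{\rho(p),\rho(q)\}$, both $D_np$ and $D_nq$ are bounded. By (S2), so is $D_n(pq)$; now apply (1). The symmetry holds because $p^{-1}=-p$.

(3) Let $F\subseteq N$ be a bounded Borel fundamental domain for the lattice. The cells
\[
D_r(xF\times\{m\})=D_r(x,m)\cdot_rD_r(F\times\{0\})
\]
tile the slice $t=m/r$, and each has volume $J_r\operatorname{vol}(F)$. Since $D_r\to0$ and (S2) holds, the cells meeting a given bounded set have diameters tending to zero uniformly. So the sums are Riemann sums. The count follows because $\{\rho\le n\}$ lies between $\{|D_np|\le1\}$ and $\{|D_np|\le C\}$.

(4) If $D_{r_k}p_k$ and $D_{r_k}q_k$ have the same limit, then $D_{r_k}(p_k^{-1}q_k)$ and $D_{r_k}(q_kp_k^{-1})$ tend to $0$ by (S2). By (1), $v_k(p_k)-v_k(q_k)\to0$. By (3), the rescaled lattices become dense. The diagonal argument of the Arzel\`a--Ascoli theorem now applies.
\end{proof}

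\end{document}
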